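\documentclass[11pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amssymb,amsmath,amsthm,mathrsfs,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=black,urlcolor=black]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Hs}{\mathscr{H}}
\newcommand{\norm}[1]{\|#1\|}

\subjclass[2020]{Primary: 46B15, 46B26; Secondary: 46B03, 46E30, 60G42.}
\keywords{Unconditional basis, non-separable $L_p$-space, primary Banach space, uniform primary factorisation property, martingale square function}

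\begin{document}

\title[$L_p$-spaces of density $\aleph_1$]{Unconditional bases and primariness of $L_p$-spaces of density $\aleph_1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove in ZFC that, for $1<p<\infty$, every $L_p$-space of density $\aleph_1$ has an unconditional basis. This answers a question left open in 1973 by Enflo and Rosenthal, who showed that for $p\neq2$ the $L_p$-space of a finite measure has no such basis once its density reaches $\aleph_\omega$. Our basis is a two-parameter Haar system on $\{-1,1\}^{\omega_1}$, built from coherent enumerations of the countable ordinals. As applications, we show that $\ell_p(\Gamma,L_p(\{-1,1\}^{\omega_1}))$ has the uniform primary factorisation property for every non-empty set $\Gamma$, and we determine all primary $L_p$-spaces of density $\aleph_1$.
\end{abstract}

\maketitle

\tableofcontents

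\section{Introduction and organisation}

A Banach space $X$ is \emph{primary} if, whenever $X=Y\oplus Z$, one of $Y$ and $Z$ is isomorphic to $X$. The space $L_p[0,1]$ is primary by a theorem of Enflo \cite{Maurey}; see also \cite{AEO}. For $1<p<\infty$, this result and much of the isomorphic theory of $L_p[0,1]$ rest on the theorem of Paley and Marcinkiewicz \cite{Paley,Marcinkiewicz} that the Haar system is an unconditional basis.

Primariness of non-separable spaces has recently been studied through the uniform primary factorisation property (UPFP); see Definition~\ref{def:UPFP}. Acuaviva and Kania \cite{AK} transferred this property to uncountable direct sums. Acuaviva \cite{Acuaviva} proved it for $\ell_1(\Gamma,L_1[0,1])$ for every set $\Gamma$, and deduced that $C[0,1]^*$ is primary. For the Lebesgue spaces in these results, the non-separability comes from the index set of the sum. By Maharam's theorem, a general $L_p$-space also has summands $L_p(\{-1,1\}^\kappa)$ with $\kappa$ uncountable. To treat them, one first needs to know whether anything can take the place of the Haar basis.

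This is an old problem. Enflo and Rosenthal \cite{ER} proved that if $1<p<\infty$, $p\neq2$, $\mu$ is a finite measure and $L_p(\mu)$ has density at least $\aleph_\omega$, then $L_p(\mu)$ has no unconditional basis. They left open whether non-separability alone is enough for this conclusion. To our knowledge the problem has remained open, already for density $\aleph_1$; see also Johnson and Schechtman \cite{JS}. Our main result shows that non-separability is not enough.

\begin{theorem}\label{th:main1}
There is an orthogonal system of continuous $\{-1,0,1\}$-valued functions on $\{-1,1\}^{\omega_1}$ which is an unconditional basis of $L_p(\{-1,1\}^{\omega_1})$ for every $1<p<\infty$. Consequently, for $1<p<\infty$, every space $L_p(\mu)$ of density at most $\aleph_1$ has an unconditional basis.
\end{theorem}

No additional set-theoretic axiom is used. At the cardinality of the continuum, on the other hand, the answer depends on the axioms.

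\begin{corollary}
Let $1<p<\infty$, $p\neq2$. The assertion that $L_p(\{-1,1\}^{\mathfrak c})$ has an unconditional basis is independent of $\mathrm{ZFC}$.
\end{corollary}

\begin{proof}
Under $\mathrm{CH}$ the assertion follows from Theorem~\ref{th:main1}. If $\mathfrak c>\aleph_\omega$, it fails by the theorem of Enflo and Rosenthal.
\end{proof}

The basis allows us to extend Enflo's theorem to the first uncountable Maharam type.

\begin{theorem}\label{th:main2}
Let $1<p<\infty$. For every non-empty set $\Gamma$, the space $\ell_p(\Gamma,L_p(\{-1,1\}^{\omega_1}))$ has the UPFP and is primary. In particular, $L_p(\{-1,1\}^{\omega_1})$ is primary.
\end{theorem}

This settles the primariness problem for reflexive Lebesgue spaces of density $\aleph_1$.

\begin{corollary}\label{cor:classification}
Let $1<p<\infty$. A space $L_p(\mu)$ of density $\aleph_1$ is primary if and only if it is isomorphic to one of
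\[
\ell_p(\omega_1),\quad \ell_p(\omega_1,L_p[0,1]),\quad L_p(\{-1,1\}^{\omega_1}),\quad \ell_p(\omega_1,L_p(\{-1,1\}^{\omega_1})).
\]
\end{corollary}

\begin{proof}
The last two spaces are primary by Theorem~\ref{th:main2}. The scalar field has the UPFP, and so does $L_p[0,1]$ by \cite[Theorem~3.1]{LS}. Hence the first two spaces have the UPFP by Lemma~\ref{lem:large}, and are primary by the decomposition method. Conversely, if $L_p(\mu)$ is primary, then it is isomorphic to one of the three summands in Maharam's decomposition \eqref{eq:maharam}. That summand has density $\aleph_1$, so it is on the list.
\end{proof}

\subsection{Organisation and proof strategy}

Let $r_\alpha$, $\alpha<\omega_1$, be the coordinate functions on $\{-1,1\}^{\omega_1}$. The martingale differences of a function $f$ along $\omega_1$ have the form $r_\alpha f_\alpha$, where $f_\alpha$ depends on the countably many coordinates below $\alpha$. We enumerate these coordinates in order type at most $\omega$ and expand $f_\alpha$ in the resulting Haar system. The difficulty is that the enumeration has to change with $\alpha$, so the second expansion is not governed by a single filtration. In Section~\ref{sec:notation} we choose the enumerations coherently, by means of Todor\v{c}evi\'c's subadditive function $\rho$ \cite{Todorcevic}, and define the basis.

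Coherence implies that a coordinate $\beta$ can contribute to these enumerations in only two ways. One produces an ordinary martingale, and the other a martingale indexed by a forest; see Lemma~\ref{lem:splitting}. Section~\ref{sec:forests} proves a vector-valued maximal inequality for forest martingales. In Section~\ref{sec:square} we use it to bound, by a single function, the square functions of all the enumerations at once. Unconditionality then passes from $L_s$ to $L_{2s}$ by a doubling argument in the tradition of M.~Riesz and Cotlar \cite{Cotlar}. Starting from $L_2$, this proves Theorem~\ref{th:main1}.

In Section~\ref{sec:diagonal} we reduce an arbitrary operator to one which is exactly diagonal with respect to the basis, and prove Theorem~\ref{th:main2}. Section~\ref{sec:final} discusses the larger cardinals, which our method does not reach.

\section{Notation and preliminary results}\label{sec:notation}

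We work with real scalars; the complex case is covered in Remark~\ref{rem:complex}. The exponent conjugate to $p$ is $p'$. The symbols $\lesssim_p$ and $\approx_p$ denote inequalities up to constants depending only on $p$. An ordinal is identified with the set of smaller ordinals.

A family $(x_i)$ of non-zero vectors with dense linear span is an \emph{unconditional basis} if there is a constant $K$ such that
\[
\Big\|\sum_i\varepsilon_ia_ix_i\Big\|\leq K\Big\|\sum_ia_ix_i\Big\|
\]
for all finitely supported scalars $(a_i)$ and all signs $(\varepsilon_i)$. Every vector then has a unique unconditionally convergent expansion, and $x_i\mapsto\lambda_ix_i$ defines an operator of norm at most $K\sup_i|\lambda_i|$.

\begin{definition}\label{def:UPFP}
A Banach space $X$ has the \emph{$C$-primary factorisation property} ($C$-PFP) if, for each operator $T$ on $X$, there are $T'\in\{T,I_X-T\}$ and operators $U,V$ on $X$ with $UT'V=I_X$ and $\norm U\norm V\leq C$. It has the \emph{UPFP} if it has the $C$-PFP for some $C$.
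\end{definition}

If $X$ has the UPFP and $X=Y\oplus Z$, then $Y$ or $Z$ contains a complemented copy of $X$. If also $X\simeq\ell_p(X)$, then $X$ is primary by Pe{\l}czy\'nski's decomposition method \cite{Pelczynski}.

\subsection{The Cantor group}

Let $\Omega=\{-1,1\}^{\omega_1}$, with its uniform product probability $\Pp$ and expectation $\E$. For finite $A\subseteq\omega_1$, put $r_A=\prod_{\alpha\in A}r_\alpha$ and $\widehat f(A)=\E fr_A$. A \emph{polynomial} is a function depending on finitely many coordinates, that is, a linear combination of the $r_A$. Polynomials are dense in $L_p(\Omega)$ for $p<\infty$, and every element of $L_p(\Omega)$ depends on countably many coordinates.

For $D\subseteq\omega_1$, let $E_D$ be the conditional expectation with respect to the coordinates in $D$. Thus $E_Dr_A=r_A$ if $A\subseteq D$, and $E_Dr_A=0$ otherwise. In particular, $E_\alpha$ conditions on the coordinates below $\alpha$.

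We use Burkholder's inequality \cite{Burkholder} in the following form. Let $1<p<\infty$, let $c$ be a scalar, let $\alpha_1,\dots,\alpha_n$ be distinct, and let $g_j\in L_p(\Omega)$ depend only on coordinates below $\alpha_j$. Then
\begin{equation}\label{eq:burkholder}
\Big\|c+\sum_jr_{\alpha_j}g_j\Big\|_p\approx_p\Big\|\Big(c^2+\sum_jg_j^2\Big)^{1/2}\Big\|_p .
\end{equation}

We also need two consequences of Maharam's theorem \cite{Maharam}; see \cite[Sections~14 and~15]{Lacey}. First, if $Z\subseteq\Omega$ has positive measure, there is an isomorphism $\theta$ from the measure algebra of $\Omega$ onto that of $Z$ with $\Pp(\theta B)=\Pp(Z)\Pp(B)$. In particular, $\ell_p(\Gamma,L_p(\Omega))$ is isometric to $L_p(\Omega)$ when $\Gamma$ is non-empty and countable. Second, every space $L_p(\mu)$ of density at most $\aleph_1$ is isometric to
\begin{equation}\label{eq:maharam}
\ell_p(\Gamma_0)\oplus_p\ell_p(\Gamma_1,L_p[0,1])\oplus_p\ell_p(\Gamma_2,L_p(\Omega))
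\end{equation}
for some sets $\Gamma_0,\Gamma_1,\Gamma_2$ of cardinality at most $\aleph_1$.

\subsection{Coherent enumerations}

The next lemma restates the existence of Todor\v{c}evi\'c's function $\rho$ \cite{Todorcevic}. We include the short proof.

\begin{lemma}[Coherent exhaustions]\label{lem:rho}
There are finite sets $F_k(\alpha)$, for $k\geq0$ and $\alpha<\omega_1$, such that
\begin{enumerate}[label=(\roman*)]
\item $\varnothing=F_0(\alpha)\subseteq F_1(\alpha)\subseteq\cdots$ and $\bigcup_kF_k(\alpha)=\alpha$;
\item if $\gamma\in F_k(\alpha)$, then $F_k(\alpha)\cap\gamma=F_k(\gamma)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use recursion on $\alpha$. Put $F_k(0)=\varnothing$. At a successor, put $F_0(\alpha+1)=\varnothing$ and $F_k(\alpha+1)=F_k(\alpha)\cup\{\alpha\}$ for $k\geq1$.

If $\alpha$ is a limit ordinal, choose $\alpha_1<\alpha_2<\cdots$ with supremum $\alpha$, and integers $1\leq k_1<k_2<\cdots$ with $\alpha_n\in F_{k_{n+1}}(\alpha_{n+1})$. Put $F_k(\alpha)=\varnothing$ for $k<k_1$, and $F_k(\alpha)=F_k(\alpha_n)$ for $k_n\leq k<k_{n+1}$. Property (ii) is inherited from the $\alpha_n$. Moreover, (ii) gives $F_k(\alpha_n)\subseteq F_k(\alpha_{n+1})$ for $k\geq k_{n+1}$. Hence the sets $F_k(\alpha)$ increase, and $F_k(\alpha_n)\subseteq F_k(\alpha)$ whenever $k\geq k_n$. This proves (i).
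\end{proof}

Fix such a family. For $\beta<\alpha$, let $\rho(\beta,\alpha)$ be the least $k$ with $\beta\in F_k(\alpha)$. Order the elements $\beta$ of $\alpha$ lexicographically by the pairs $(\rho(\beta,\alpha),\beta)$, and call this linear order $\prec_\alpha$. The set of $\prec_\alpha$-predecessors of $\beta$ is the finite set
\[
D_{\alpha,\beta}=F_{k-1}(\alpha)\cup(F_k(\alpha)\cap\beta),\qquad k=\rho(\beta,\alpha).
\]

\begin{lemma}\label{lem:coherence}
Let $\beta<\alpha<\omega_1$ and $k=\rho(\beta,\alpha)$.
\begin{enumerate}[label=(\roman*)]
\item $D_{\alpha,\beta}\cap\beta=F_k(\beta)$.
\item If $\gamma\in D_{\alpha,\beta}$ and $\gamma>\beta$, then $D_{\alpha,\beta}\cap\gamma=D_{\gamma,\beta}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $\beta\in F_k(\alpha)$, we have $D_{\alpha,\beta}\cap\beta=F_k(\alpha)\cap\beta=F_k(\beta)$. In (ii) we have $\gamma\in F_{k-1}(\alpha)$, so $F_j(\gamma)=F_j(\alpha)\cap\gamma$ for both $j=k-1$ and $j=k$. Thus $\rho(\beta,\gamma)=k$, and the claim follows from the formula for $D_{\gamma,\beta}$.
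\end{proof}

\subsection{The basis}

By an \emph{atom} of a finite set $D\subseteq\omega_1$ we mean a subset of $\Omega$ obtained by prescribing all the coordinates in $D$.

\begin{definition}
The system $\Hs$ consists of the constant function $1$, the functions $r_\alpha$ for $\alpha<\omega_1$, and the functions
\[
r_\alpha r_\beta\one_Q,\qquad \beta<\alpha<\omega_1,\quad Q\text{ an atom of }D_{\alpha,\beta}.
\]
\end{definition}

For fixed $\beta<\alpha$, the functions $r_\alpha r_\beta\one_Q$ are disjointly supported. They span the same space as the functions $r_\alpha r_\beta r_A$ with $A\subseteq D_{\alpha,\beta}$. A finite set with at least two elements has the form $\{\alpha,\beta\}\cup A$ with $A\subseteq D_{\alpha,\beta}$ for exactly one pair: $\alpha$ is its maximum, and $\beta$ is the $\prec_\alpha$-last of its other elements. Hence $\Hs$ is orthogonal, and its linear span is the space of polynomials.

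For a polynomial $f$, put $f_\alpha=E_\alpha(r_\alpha f)$ and $f_{\alpha,\beta}=E_{D_{\alpha,\beta}}(r_\alpha r_\beta f)$. Then
\begin{equation}\label{eq:expansion}
f=\widehat f(\varnothing)+\sum_\alpha r_\alpha f_\alpha,\qquad f_\alpha=\widehat f(\{\alpha\})+\sum_{\beta<\alpha}r_\beta f_{\alpha,\beta},
\end{equation}
with finitely many non-zero terms. If $D$ is an initial segment of $\prec_\alpha$, then $E_Df_\alpha$ is obtained by restricting the last sum to $\beta\in D$. Define two square functions by
\[
(S_1f)^2=\widehat f(\varnothing)^2+\sum_\alpha f_\alpha^2,\qquad
(S_2f)^2=\widehat f(\varnothing)^2+\sum_\alpha\Big(\widehat f(\{\alpha\})^2+\sum_{\beta<\alpha}f_{\alpha,\beta}^2\Big).
\]
By \eqref{eq:burkholder}, $\norm{S_1f}_p\approx_p\norm f_p$. If $f=\sum_{h\in\Hs}a_hh$, then $(S_2f)^2=\sum_ha_h^2h^2$.

Let $K_p\in[1,\infty]$ be the supremum of the $L_p$-norms of the maps $\sum a_hh\mapsto\sum\varepsilon_ha_hh$ on the polynomials, over all choices of signs. Orthogonality gives $K_2=1$ and $K_p=K_{p'}$. By Khintchine's inequality,
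\begin{equation}\label{eq:khintchine}
K_p<\infty\quad\Longleftrightarrow\quad\norm f_p\approx_p\norm{S_2f}_p\text{ for all polynomials }f.
\end{equation}

\section{A maximal inequality for forests}\label{sec:forests}

In this section we estimate the largest sum of martingale differences along a branch of a forest. We shall need many different forests at the same time. We therefore prove a weighted estimate in which the condition on the weight refers only to the order of $\omega_1$, and not to the forest.

Sums of this kind appear in the work of Bourgain, Rosenthal and Schechtman \cite{BRS}. Traversing a tree to obtain a one-parameter process is also a familiar device; see, for example, \cite{BPP}. Throughout the section, $I$ is a finite subset of $\omega_1$, and all functions depend only on the coordinates in $I$.

\begin{definition}\label{def:forest}
A \emph{forest martingale} on $I$ consists of a final segment $V$ of $I$, a strict partial order $\lhd$ on $V$, and functions $(a_\gamma)_{\gamma\in V}$ such that
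\begin{enumerate}[label=(\alph*)]
\item $\gamma\lhd\alpha$ implies $\gamma<\alpha$, and the $\lhd$-predecessors of each element are linearly ordered by $\lhd$;
\item $a_\gamma$ depends only on the coordinates in $(I\setminus V)\cup\{\delta\in V:\delta\lhd\gamma\}$.
\end{enumerate}
Its branch sums, maximal function and square function are
\[
X_\alpha=\sum_{\gamma\unlhd\alpha}r_\gamma a_\gamma,\qquad M=\max_{\alpha\in V}|X_\alpha|,\qquad S=\Big(\sum_{\gamma\in V}a_\gamma^2\Big)^{1/2}.
\]
If $V$ is empty, we put $M=0$.
\end{definition}

\begin{lemma}[Two traversals]\label{lem:traversal}
For every forest martingale and all $\lambda,\delta>0$,
\[
E_{I\setminus V}\one_{\{M>3\lambda,\ S\leq\delta\lambda\}}\leq2\delta^2.
\]
\end{lemma}

\begin{proof}
Fix the values of the coordinates in $I\setminus V$. Associate with $\gamma\in V$ the increasing sequence of all $\gamma'\unlhd\gamma$. Define two linear orders $<_1$ and $<_2$ on $V$ by comparing these sequences as follows. In both orders, a proper initial segment of a sequence precedes that sequence. Otherwise we look at the first place where the sequences differ. The one with the smaller entry comes first in $<_1$, and the one with the larger entry comes first in $<_2$.

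Both orders extend $\lhd$. Hence, for $i=1,2$, the partial sums of $\sum r_\gamma a_\gamma$ in the order $<_i$ form a martingale. Let $M_i$ be its maximal function.

For $\alpha\in V$, let $L(\alpha)$ be the set of all $\gamma<_1\alpha$ which are $\lhd$-incomparable with $\alpha$. From the definitions,
\[
\{\gamma:\gamma\unlhd\alpha\}=\{\gamma:\gamma\leq_1\alpha\}\setminus L(\alpha),\qquad
L(\alpha)=\{\gamma:\gamma>_2\alpha'\text{ for every }\alpha'\unrhd\alpha\}.
\]
Thus $L(\alpha)$ is a final segment for $<_2$. So $X_\alpha$ is a partial sum in the first order minus a tail sum in the second, and $M\leq M_1+2M_2$.

Fix $i$, and replace $a_\gamma$ by zero whenever $\sum_{\gamma'\leq_i\gamma}a_{\gamma'}^2>\delta^2\lambda^2$. This condition depends only on coordinates preceding $\gamma$ in $<_i$. We therefore obtain a martingale with second moment at most $\delta^2\lambda^2$, which agrees with the original one on $\{S\leq\delta\lambda\}$. By Doob's weak inequality, $\Pp(M_i>\lambda,\ S\leq\delta\lambda)\leq\delta^2$. Adding the estimates for $i=1,2$ completes the proof.
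\end{proof}

The next step uses the good-$\lambda$ method; see \cite{Burkholder}.

\begin{lemma}[Weighted estimate]\label{lem:weighted}
Let $\kappa\geq1$, and let $v$ be a positive function with $v\leq\kappa E_{t+1}v$ for every $t\in I$. Then every forest martingale on $I$ satisfies
\[
\E M^2v\leq5000\,\kappa\,\E S^2v.
\]
\end{lemma}

\begin{proof}
Write $v(B)=\E\one_Bv$, and fix $\lambda>0$ and $0<\delta\leq1$. On $\{M>\lambda\}$, let $\tau$ be the least ordinal $\alpha\in V$ with $|X_\alpha|>\lambda$. For $t\in V$, the event $\{\tau=t\}$ depends only on coordinates at most $t$.

Restricting $\lhd$ and $(a_\gamma)$ to $V'=\{\gamma\in V:\gamma>t\}$ gives a forest martingale, with maximal function $M'$ and square function $S'\leq S$. On $\{\tau=t,\ S\leq\delta\lambda\}$ we have $|X_\alpha|\leq\lambda$ for $\alpha<t$, and $|X_t|\leq\lambda+|a_t|\leq2\lambda$. For $\alpha>t$, the terms of $X_\alpha$ with index at most $t$ add up either to zero or to $X_{\alpha'}$ for some $\alpha'\leq t$. So $M\leq2\lambda+M'$ on this event. It follows that
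\[
\{\tau=t,\ M>5\lambda,\ S\leq\delta\lambda\}\subseteq\{\tau=t\}\cap B_t,
\]
where $B_t=\{M'>3\lambda,\ S'\leq\delta\lambda\}$. Lemma~\ref{lem:traversal} gives $E_{t+1}\one_{B_t}\leq2\delta^2$. Hence
\[
v(\{\tau=t\}\cap B_t)\leq\kappa\,\E\big(\one_{\{\tau=t\}}\one_{B_t}E_{t+1}v\big)\leq2\kappa\delta^2v(\tau=t).
\]
Summing over $t$, we obtain
\[
v(M>5\lambda)\leq2\kappa\delta^2v(M>\lambda)+v(S>\delta\lambda).
\]
Integration against $2\lambda\,d\lambda$ yields
\[
\tfrac1{25}\E M^2v\leq2\kappa\delta^2\E M^2v+\delta^{-2}\E S^2v.
\]
Now take $\delta^2=1/(100\kappa)$.
\end{proof}

We pass to a vector-valued estimate with Rubio de Francia's iteration \cite{RdF}.

\begin{proposition}[Maximal inequality for many forests]\label{prop:forests}
Let $1<q\leq2$. Consider finitely many forest martingales on $I$, with possibly different forests, maximal functions $M^{(j)}$ and square functions $S^{(j)}$. Then
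\[
\Big\|\Big(\sum_j(M^{(j)})^2\Big)^{1/2}\Big\|_q\leq200\sqrt{q'}\,\Big\|\Big(\sum_j(S^{(j)})^2\Big)^{1/2}\Big\|_q.
\]
\end{proposition}

\begin{proof}
Call the functions inside the two norms $\mathbf M$ and $\mathbf S$. We may assume that $\mathbf S\neq0$. Put $\mathcal Dg=\max\{\E|g|,\max_{t\in I}E_{t+1}|g|\}$. By Doob's inequality, $\norm{\mathcal Dg}_q\leq q'\norm g_q$. The function
\[
w=\sum_{n\geq0}(2q')^{-n}\mathcal D^n\mathbf S
\]
is strictly positive and satisfies $w\geq\mathbf S$, $\norm w_q\leq2\norm{\mathbf S}_q$ and $\mathcal Dw\leq2q'w$.

Let $v=w^{q-2}$. Since $x\mapsto x^{q-2}$ is convex and non-increasing,
\[
v\leq(2q')^{2-q}(E_{t+1}w)^{q-2}\leq2q'E_{t+1}v\qquad(t\in I).
\]
Applying Lemma~\ref{lem:weighted} to each forest and summing, we get
\[
\E\mathbf M^2v\leq10^4q'\,\E\mathbf S^2v\leq10^4q'\,\E w^q.
\]
By H\"older's inequality,
\[
\E\mathbf M^q\leq(\E\mathbf M^2v)^{q/2}(\E w^q)^{1-q/2}\leq(10^4q')^{q/2}\,\E w^q,
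\]
and the result follows.
\end{proof}

\section{Square function estimates and proof of the main theorem}\label{sec:square}

For a polynomial $u$, define
\[
Gu=\sup_{\alpha<\omega_1}\Big(\sum_{\beta<\alpha}\big|E_{D_{\alpha,\beta}}(r_\beta u)\big|^2\Big)^{1/2}.
\]
Only finitely many different functions occur in this supremum. For fixed $\alpha$, the expression is the square function of the martingale differences of $E_\alpha u$ along $\prec_\alpha$. We first bound $G$ on $L_q$, and then show that $G$ controls the difference between $S_1$ and $S_2$.

\subsection{A common majorant for the square functions}

The following identity is the point at which coherence enters.

\begin{lemma}[Splitting]\label{lem:splitting}
Let $u$ be a polynomial, $\beta<\alpha$ and $k=\rho(\beta,\alpha)$. Then
\begin{equation}\label{eq:splitting}
E_{D_{\alpha,\beta}}(r_\beta u)=E_{F_k(\beta)}u_\beta+\sum_{\gamma\in D_{\alpha,\beta},\ \gamma>\beta}r_\gamma u_{\gamma,\beta}.
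\end{equation}
\end{lemma}

\begin{proof}
The left-hand side is $\sum_{A\subseteq D_{\alpha,\beta}}\widehat u(A\cup\{\beta\})r_A$. By Lemma~\ref{lem:coherence}(i), the sets $A\subseteq\beta$ in this sum are exactly the subsets of $F_k(\beta)$. They contribute $E_{F_k(\beta)}u_\beta$.

Every other set $A$ has a maximum $\gamma>\beta$, which belongs to $D_{\alpha,\beta}$. By Lemma~\ref{lem:coherence}(ii), the sets with this maximum are exactly the sets $A'\cup\{\gamma\}$ with $A'\subseteq D_{\gamma,\beta}$. They contribute $r_\gamma u_{\gamma,\beta}$.
\end{proof}

To handle the first term in \eqref{eq:splitting}, put $u_\beta^*=\max_{k\geq0}|E_{F_k(\beta)}u_\beta|$.

\begin{lemma}[Linearisation]\label{lem:linearisation}
Let $1<q<\infty$ and suppose that $K_q<\infty$. Then every polynomial $u$ satisfies
\[
\Big\|\Big(\sum_\beta(u_\beta^*)^2\Big)^{1/2}\Big\|_q\lesssim_qK_q\norm u_q.
\]
\end{lemma}

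\begin{proof}
Fix $\beta$. Put $Y_{-1}=0$ and $Y_k=E_{F_k(\beta)}u_\beta$ for $k\geq0$. This martingale is eventually constant. Define stopping times by $\tau_0=-1$ and
\[
\tau_j=\min\{k>\tau_{j-1}:|Y_k|>2|Y_{\tau_{j-1}}|\},
\]
where $\tau_j=\infty$ if $\tau_{j-1}=\infty$ or there is no such $k$. For $j\geq1$, let
\[
\Delta_{\beta,j}=\sum_{k\geq0}\one_{\{\tau_{j-1}<k\leq\tau_j\}}(Y_k-Y_{k-1}).
\]
At a point where $u_\beta^*\neq0$, let $J\geq1$ be the last index with $\tau_J<\infty$. Then $u_\beta^*\leq2|Y_{\tau_J}|$ and $|\Delta_{\beta,J}|=|Y_{\tau_J}-Y_{\tau_{J-1}}|\geq|Y_{\tau_J}|/2$. Therefore
\begin{equation}\label{eq:linear}
(u_\beta^*)^2\leq16\sum_j\Delta_{\beta,j}^2.
\end{equation}

Now choose signs $\varepsilon_{\beta,j}$. For each $k\geq0$, the function
\[
\eta_{\beta,k}=\sum_j\varepsilon_{\beta,j}\one_{\{\tau_{j-1}<k\leq\tau_j\}}
\]
takes values in $\{-1,1\}$. It is constant if $k=0$, and depends only on the coordinates in $F_{k-1}(\beta)$ if $k\geq1$. By \eqref{eq:expansion},
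\[
\sum_j\varepsilon_{\beta,j}\Delta_{\beta,j}=\eta_{\beta,0}\,\widehat u(\{\beta\})+\sum_{\gamma<\beta}\eta_{\beta,\rho(\gamma,\beta)}\,r_\gamma u_{\beta,\gamma}.
\]
If $k=\rho(\gamma,\beta)$, then $F_{k-1}(\beta)\subseteq D_{\beta,\gamma}$, so $\eta_{\beta,k}$ is constant on each atom of $D_{\beta,\gamma}$. It follows that $\sum_{\beta,j}\varepsilon_{\beta,j}r_\beta\Delta_{\beta,j}$ is obtained from $u-\E u$ by changing the signs of some coefficients with respect to $\Hs$. Its $L_q$-norm is thus at most $2K_q\norm u_q$. Average over the signs, and apply Khintchine's inequality and \eqref{eq:linear}.
\end{proof}

\begin{proposition}[Common majorant]\label{prop:majorant}
Let $1<q\leq2$ and suppose that $K_q<\infty$. Then $\norm{Gu}_q\lesssim_q\norm u_q$ for every polynomial $u$.
\end{proposition}

\begin{proof}
Let $I$ be a finite set containing the coordinates on which $u$ depends. All the functions in \eqref{eq:splitting} depend only on coordinates in $I$. They vanish if $\beta\notin I$, and $u_{\gamma,\beta}=0$ if $\gamma\notin I$.

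Fix $\beta\in I$. For ordinals $\gamma,\alpha>\beta$, write $\gamma\lhd\alpha$ if $\gamma\in D_{\alpha,\beta}$. By Lemma~\ref{lem:coherence}(ii), if $\gamma\lhd\alpha$, then the predecessors of $\gamma$ are exactly those predecessors of $\alpha$ which are smaller than $\gamma$. Hence $\lhd$ is transitive, and the predecessors of each element are linearly ordered.

The function $u_{\gamma,\beta}$ depends only on the coordinates in $I\cap D_{\gamma,\beta}$. Each of these is either smaller than $\beta$ or a $\lhd$-predecessor of $\gamma$. Thus the set $V=\{\gamma\in I:\gamma>\beta\}$, the order $\lhd$ and the functions $a_\gamma=u_{\gamma,\beta}$ form a forest martingale on $I$. Let $M^{(\beta)}$ be its maximal function.

For every $\alpha>\beta$, the sum in \eqref{eq:splitting} is zero or a branch sum of this forest martingale. Consequently,
\[
Gu\leq\Big(\sum_{\beta\in I}(u_\beta^*)^2\Big)^{1/2}+\Big(\sum_{\beta\in I}(M^{(\beta)})^2\Big)^{1/2}.
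\]
Lemma~\ref{lem:linearisation} bounds the first term. For the second, Proposition~\ref{prop:forests} and \eqref{eq:khintchine} give
\[
\Big\|\Big(\sum_\beta(M^{(\beta)})^2\Big)^{1/2}\Big\|_q\lesssim_q\Big\|\Big(\sum_\beta\sum_{\gamma>\beta}u_{\gamma,\beta}^2\Big)^{1/2}\Big\|_q\leq\norm{S_2u}_q\lesssim_q\norm u_q.\qedhere
\]
\end{proof}

\subsection{Proof of the main theorem}

It remains to compare the two square functions.

\begin{lemma}[Comparison]\label{lem:comparison}
For all polynomials $f$ and $u$,
\[
\big|\E\big[\big((S_1f)^2-(S_2f)^2\big)u\big]\big|\leq2\,\E\big[S_1f\cdot S_2f\cdot Gu\big].
\]
\end{lemma}

\begin{proof}
Squaring the expansion of $f_\alpha$ in \eqref{eq:expansion}, and grouping each cross term with its $\prec_\alpha$-later index, we find that
\[
(S_1f)^2-(S_2f)^2=2\sum_\alpha\sum_{\beta<\alpha}r_\beta f_{\alpha,\beta}\,E_{D_{\alpha,\beta}}f_\alpha.
\]
Write $D=D_{\alpha,\beta}$. As $f_{\alpha,\beta}$ depends only on the coordinates in $D$,
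\[
\E\big[r_\beta f_{\alpha,\beta}(E_Df_\alpha)u\big]=\E\big[f_{\alpha,\beta}(E_Df_\alpha)E_D(r_\beta u)\big]=\E\big[f_{\alpha,\beta}f_\alpha E_D(r_\beta u)\big].
\]
The Cauchy--Schwarz inequality, first in $\beta$ and then in $\alpha$, gives
\begin{align*}
\sum_\alpha|f_\alpha|\sum_{\beta<\alpha}|f_{\alpha,\beta}|\,\big|E_{D_{\alpha,\beta}}(r_\beta u)\big|
&\leq Gu\sum_\alpha|f_\alpha|\Big(\sum_{\beta<\alpha}f_{\alpha,\beta}^2\Big)^{1/2}\\
&\leq Gu\cdot S_1f\cdot S_2f.\qedhere
\end{align*}
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main1}]
We claim that if $2\leq s<\infty$ and $K_s<\infty$, then $K_{2s}<\infty$. Indeed, $K_{s'}=K_s$, so Proposition~\ref{prop:majorant} applies with $q=s'$. Let $f$ be a polynomial, and put
\[
a=\norm{S_1f}_{2s},\qquad b=\norm{S_2f}_{2s},\qquad N=(S_1f)^2-(S_2f)^2.
\]
Since $N$ is a polynomial, there is a polynomial $u$ with $\norm u_{s'}=1$ and $\E Nu=\norm N_s$. By Lemma~\ref{lem:comparison} and H\"older's inequality,
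\[
|a^2-b^2|\leq\norm N_s\leq2ab\norm{Gu}_{s'}\leq Cab,
\]
where $C$ depends only on $s$. Hence $a\leq(1+C)b$ and $b\leq(1+C)a$. Together with \eqref{eq:burkholder}, this shows that $\norm f_{2s}\approx_s\norm{S_2f}_{2s}$. The claim now follows from \eqref{eq:khintchine}.

Since $K_2=1$, we obtain $K_{2^n}<\infty$ for every $n\in\N$. Interpolation gives $K_p<\infty$ for $2\leq p<\infty$, and duality gives the same for $1<p\leq2$. The span of $\Hs$ is dense, so $\Hs$ is an unconditional basis of $L_p(\Omega)$ for every $1<p<\infty$.

Finally, a space $L_p(\mu)$ of density at most $\aleph_1$ has the form \eqref{eq:maharam}. Take the Haar system in each copy of $L_p[0,1]$ and the system $\Hs$ in each copy of $L_p(\Omega)$. Together with the unit vectors of $\ell_p(\Gamma_0)$, they form an unconditional basis.
\end{proof}

\section{Diagonal reduction and primariness}\label{sec:diagonal}

We now prove Theorem~\ref{th:main2}. As in the separable theory \cite{GG,AEO}, we build a copy of the basis on which a given operator has a large diagonal. Here there are uncountably many unused coordinates at each stage, so the off-diagonal entries can be made exactly zero.

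Fix $1<p<\infty$, and let $X=\ell_p(\Gamma,L_p(\Omega))$, so that $X^*=\ell_{p'}(\Gamma,L_{p'}(\Omega))$. Let $J_\gamma$ denote the embedding of the $\gamma$-th summand in either space. For a set $B\subseteq\Omega$ of positive measure, put
\[
e(\gamma,B,\alpha)=J_\gamma(r_\alpha\one_B),
\]
which we regard as an element of both $X$ and $X^*$. Given an operator $T$ on $X$, we call $B$ \emph{$(T,\gamma)$-large} if
\[
\langle Te(\gamma,B,\alpha),e(\gamma,B,\alpha)\rangle\geq\Pp(B)/2
\]
for uncountably many $\alpha<\omega_1$.

\subsection{Diagonal reduction}

\begin{lemma}[Exhaustion]\label{lem:exhaustion}
Let $T$ be an operator on $X$ and let $\gamma\in\Gamma$. There are $T_\gamma\in\{T,I_X-T\}$ and a set $Z_\gamma\subseteq\Omega$ of positive measure with the following property. Every subset of $Z_\gamma$ of positive measure is, up to a null set, a countable disjoint union of $(T_\gamma,\gamma)$-large sets.
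\end{lemma}

\begin{proof}
Since $\langle e(\gamma,B,\alpha),e(\gamma,B,\alpha)\rangle=\Pp(B)$, each set $B$ of positive measure is $(T,\gamma)$-large or $(I_X-T,\gamma)$-large. If every set of positive measure has a $(T,\gamma)$-large subset, take $T_\gamma=T$ and $Z_\gamma=\Omega$. Otherwise, let $Z_\gamma$ be a set of positive measure with no such subset, and take $T_\gamma=I_X-T$.

In both cases, every $B\subseteq Z_\gamma$ of positive measure has a $(T_\gamma,\gamma)$-large subset. A maximal disjoint family of such subsets is countable and covers $B$ up to a null set.
\end{proof}

\begin{proposition}[Diagonal reduction]\label{prop:diagonal}
Suppose that $|\Gamma|=1$ or $|\Gamma|=\aleph_1$, and let $T$ be an operator on $X$. There are $T'\in\{T,I_X-T\}$, operators $U,V$ on $X$ with $\norm U\norm V\lesssim_p1$, and scalars $\lambda_{\gamma,h}\geq1/2$ such that
\[
UT'VJ_\gamma h=\lambda_{\gamma,h}J_\gamma h\qquad(\gamma\in\Gamma,\ h\in\Hs).
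\]
\end{proposition}

\begin{proof}
Apply Lemma~\ref{lem:exhaustion} for each $\gamma$. There is a set $\Gamma_0\subseteq\Gamma$ with $|\Gamma_0|=|\Gamma|$ on which $T_\gamma$ takes a single value $T'$. For $\gamma\in\Gamma_0$, put $z_\gamma=\Pp(Z_\gamma)$. Let $\theta_\gamma$ be an isomorphism from the measure algebra of $\Omega$ onto that of $Z_\gamma$ which multiplies measures by $z_\gamma$. For $h\in\Hs$, let $Q_h=\{h\neq0\}$, and write $\theta_\gamma Q_h$ as a countable disjoint union of $(T',\gamma)$-large sets $B_{\gamma,h,n}$.

Enumerate the triples $(\gamma,h,n)$ by the ordinals $\xi<\omega_1$, and write $\gamma_\xi$ and $B_\xi$ for the corresponding index and set. We recursively choose a strictly increasing family $(\alpha_\xi)_{\xi<\omega_1}$ of countable ordinals such that the vectors $e_\xi=e(\gamma_\xi,B_\xi,\alpha_\xi)$ satisfy:
\begin{enumerate}[label=(\alph*)]
\item $\one_{B_\xi}$ depends only on coordinates below $\alpha_\xi$;
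\item for $\zeta<\xi$, all entries of $T'e_\zeta$ and $(T')^*e_\zeta$ depend only on coordinates below $\alpha_\xi$;
\item $\langle T'e_\xi,e_\xi\rangle\geq\Pp(B_\xi)/2$.
\end{enumerate}
This is possible because (a) and (b) concern countably many functions, and so hold for all sufficiently large $\alpha_\xi$, while (c) holds for uncountably many choices. By (a) and (b),
\begin{equation}\label{eq:offdiagonal}
\langle T'e_\zeta,e_\xi\rangle=0\qquad(\zeta\neq\xi).
\end{equation}

Write $\alpha(\gamma,h,n)$ for the ordinal chosen for the triple $(\gamma,h,n)$, and define
\[
b_{\gamma,h}=\sum_nr_{\alpha(\gamma,h,n)}\one_{B_{\gamma,h,n}}.
\]
The terms are disjointly supported, so the series converges in $L_s(\Omega)$ for $s\in\{p,p'\}$. By (a), \eqref{eq:burkholder} and passage to the limit, all finitely supported scalars $(a_h)$ satisfy
\begin{align*}
\Big\|\sum_ha_hb_{\gamma,h}\Big\|_s&\approx_p\Big\|\Big(\sum_ha_h^2\one_{\theta_\gamma Q_h}\Big)^{1/2}\Big\|_s\\
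&=z_\gamma^{1/s}\Big\|S_2\Big(\sum_ha_hh\Big)\Big\|_s\approx_pz_\gamma^{1/s}\Big\|\sum_ha_hh\Big\|_s.
\end{align*}
The last step uses Theorem~\ref{th:main1} and \eqref{eq:khintchine}. Hence $J_\gamma h\mapsto z_\gamma^{-1/s}J_\gamma b_{\gamma,h}$ defines an operator
\[
V_s\colon\ell_s(\Gamma_0,L_s(\Omega))\to\ell_s(\Gamma,L_s(\Omega)),\qquad\norm{V_s}\lesssim_p1.
\]

Put $V=V_p$ and $U=V_{p'}^*$. By \eqref{eq:offdiagonal}, $\langle UT'VJ_\gamma h,J_{\gamma'}h'\rangle=0$ unless $(\gamma,h)=(\gamma',h')$. By \eqref{eq:offdiagonal} and (c),
\[
\langle UT'VJ_\gamma h,J_\gamma h\rangle\geq z_\gamma^{-1}\sum_n\Pp(B_{\gamma,h,n})/2=\Pp(Q_h)/2=\E h^2/2.
\]
Since $\Hs$ is orthogonal and has dense span in $L_{p'}(\Omega)$, the operator $UT'V$ is diagonal with entries at least $1/2$. Identifying $\Gamma_0$ with $\Gamma$ finishes the proof.
\end{proof}

\subsection{Proof of the primariness theorem}

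Larger index sets are handled by a support argument of the kind developed in \cite{AK}, followed by the dichotomy for diagonal operators used in \cite{Acuaviva}.

\begin{lemma}[Large index sets]\label{lem:large}
Let $Y$ be a reflexive space with the $C$-PFP, and let $d$ be the larger of $\aleph_0$ and the density of $Y$. If $|\Gamma|>d$, then $\ell_p(\Gamma,Y)$ has the $C$-PFP.
\end{lemma}

\begin{proof}
Let $T$ be an operator on $\ell_p(\Gamma,Y)$, with matrix entries $T_{\gamma,\gamma'}$. Each vector has countable support, so each column has at most $d$ non-zero entries. The same argument for $T^*$ bounds the number of non-zero entries in each row. Join $\gamma$ and $\gamma'$ if $T_{\gamma,\gamma'}$ or $T_{\gamma',\gamma}$ is non-zero. The components of this graph have size at most $d$, so there are $|\Gamma|$ of them. Choosing one point from each gives a set $H$ with $|H|=|\Gamma|$ such that the compression of $T$ to $\ell_p(H,Y)$ is diagonal.

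Pass to a subset of $H$ of the same cardinality and, if necessary, replace $T$ by $I-T$. We may then assume that $U_\gamma T_{\gamma,\gamma}V_\gamma=I_Y$ for all $\gamma\in H$, where $\norm{U_\gamma}\leq C$ and $\norm{V_\gamma}\leq1$. The direct sums of these operators give the required factorisation.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main2}]
Suppose first that $|\Gamma|$ is $1$ or $\aleph_1$. Given $T$, apply Proposition~\ref{prop:diagonal}. By Theorem~\ref{th:main1}, the map $J_\gamma h\mapsto\lambda_{\gamma,h}^{-1}J_\gamma h$ extends to an operator $W$ on $X$ with $\norm W\leq2K_p$. Then $WUT'V=I_X$ and $\norm{WU}\norm V\lesssim_p1$, so $X$ has the UPFP.

If $\Gamma$ is countable, then $X$ is isometric to $L_p(\Omega)$, which has just been treated. If $|\Gamma|>\aleph_1$, apply Lemma~\ref{lem:large} with $Y=L_p(\Omega)$. In every case $X\simeq\ell_p(X)$, and therefore $X$ is primary.
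\end{proof}

\begin{remark}\label{rem:complex}
Theorem~\ref{th:main1} holds for complex scalars, as one sees by separating real and imaginary parts. In the present section, one replaces the pairing by its real part in the definition of a large set and in the lower estimates. The diagonal entries then have real part at least $1/2$, and only the constants change.
\end{remark}

\section{Final discussion and open questions}\label{sec:final}

The construction uses the cardinal $\aleph_1$ in one place: every proper initial segment of $\omega_1$ is countable, so two martingale expansions suffice to reach functions of finitely many coordinates. On $\{-1,1\}^{\omega_n}$ one would need $n+1$ expansions, with compatible choices at every step. We have not proved the corresponding estimates, and we do not know whether suitable choices exist in ZFC. Theorem~\ref{th:main1} and the theorem of Enflo and Rosenthal thus leave the following range of densities undecided.

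\begin{question}
Let $1<p<\infty$, $p\neq2$, and $2\leq n<\omega$. Does $L_p(\{-1,1\}^{\omega_n})$ have an unconditional basis?
\end{question}

One step towards $n=2$ would be to replace the forests of Section~\ref{sec:forests} by the whole family of sets $F_k(\alpha)$. The proof of Theorem~\ref{th:main1} avoids the resulting maximal function.

\begin{question}
Is the operator $u\mapsto\sup_{k,\alpha}|E_{F_k(\alpha)}u|$, defined on polynomials, bounded in the $L_q$-norm for $1<q<\infty$?
\end{question}

Our proof of primariness depends on the basis, so it cannot be carried out for $p\neq2$ at densities $\aleph_\omega$ and above.

\begin{question}
Let $1<p<\infty$. Is $L_p(\{-1,1\}^\kappa)$ primary, or does it even have the UPFP, for every infinite cardinal $\kappa$?
\end{question}

\end{document}
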